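# The total curvature of the central path is polynomial in the input size

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove that the central path of a standard form linear program with $n$ variables has total curvature $O(n^2\log^2(n\bar\chi_A))$, where $\bar\chi_A$ is the Dikin–Stewart–Todd condition number of the constraint matrix. The bound holds for all real right-hand sides and objectives. In particular, the total curvature is polynomial in the encoding length of the matrix, and is $O(n^2\log^2 n)$ for totally unimodular matrices. The previous general bounds were exponential. Our theorem shows that central paths of exponential curvature, first constructed by Allamigeon, Benchimol, Gaubert, and Joswig, require coefficients with exponentially many digits.

As our second contribution, we construct minimum-cost flow problems with $n$ arcs whose dual central path has total curvature $\Omega(n^{5/4})$. Thus the linear bound in the continuous Hirsch conjecture of Deza, Terlaky, and Zinchenko fails already for network matrices.

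## 1 Introduction

In this paper, we bound the total angle through which the central path of a linear program can turn. We work with the primal-dual pair
$$
\min\{\langle c,x\rangle : Ax=b,\ x\ge 0\},\qquad \max\{\langle b,y\rangle : A^\top y+s=c,\ s\ge 0\}, \tag{LP}
$$
where $A\in\mathbb R^{m\times n}$ has rank $m$ and $1\le m<n$. Both programs are assumed to be strictly feasible. For every $t\in\mathbb R$ there is then a unique feasible triple $(x(t),y(t),s(t))$ with $x_i(t)s_i(t)=\mu:=e^t$ for all $i$. These triples form the *central path*, which interior point methods follow towards the optimum.

**Total curvature and the continuous Hirsch conjecture.** The *total curvature* $\operatorname{TC}(z)$ of a smooth curve $z$ is the length of the curve traced by its unit tangent. Dedieu and Shub [DS05] conjectured that the total curvature of the central path is linear in the dimension. Dedieu, Malajovich, and Shub [DMS05] proved this on average over the cells of a hyperplane arrangement. Deza, Terlaky, and Zinchenko disproved it in the worst case [DTZ09]. They conjectured instead a bound linear in the number of inequalities [DTZ08], now known as the *continuous Hirsch conjecture*.

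For an individual path, the general upper bounds come from the degree of its Gauss image [DMS05]. De Loera, Sturmfels, and Vinzant [DSV12] expressed these bounds through invariants of the matroid of $A$. They are exponential in general.

**The role of large numbers.** Allamigeon, Benchimol, Gaubert, and Joswig [ABGJ18] refuted the continuous Hirsch conjecture with programs that have $3r+1$ inequalities and total curvature $\Omega(2^r)$. Their constraint matrices depend on a parameter that is taken very large. This leaves the question of whether the total curvature is polynomial in the *input size*. To our knowledge, no such bound was known even for network flows. The corresponding question for the diameter of polyhedra is open; see [DKNV21].

### 1.1 Contributions

**A polynomial upper bound.** Let
$$\bar\chi=\bar\chi_A:=\max\{\|A_B^{-1}A\| : A_B \text{ is a nonsingular } m\times m \text{ submatrix of }A\}.$$

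**Theorem 1.1.** *For all $b$ and $c$, each of the curves $x(t)$, $s(t)$, and $(x(t),s(t))$, $t\in\mathbb R$, has total curvature*
$$O\big(n\sqrt{m(n-m)}\,\log^2(n\bar\chi)\big)\le O\big(n^2\log^2(n\bar\chi)\big).$$
*More generally, consider the image of one of these curves under an injective linear map defined on $\ker A$, $\operatorname{im}A^\top$, or their product, respectively. If the map has condition number $\gamma$, the same bound holds with $\gamma\bar\chi$ in place of $\bar\chi$.*

The last part covers the $y$-coordinates, which are used for programs in inequality form.

**Corollary 1.2.** *Suppose $A$ is integral and all its subdeterminants are at most $\Delta$ in absolute value. Then the curves $x$, $s$, $y$, and $(x,y,s)$ have total curvature $O(n^2\log^2(n\Delta))$. For a rational matrix of encoding length $L_A$, the bound is $O(n^2L_A^2)$.*

Hence the total curvature is polynomial in $n$ for every matrix with entries in $\{0,\pm1\}$. It is $O(n^2\log^2n)$ for transportation and minimum-cost flow problems. Any family of rational programs with exponential curvature must have matrices of exponential encoding length.

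**A superlinear lower bound for networks.** One might hope that the continuous Hirsch conjecture survives for totally unimodular matrices. We show that it does not.

**Theorem 1.3.** *For infinitely many $n$, there is an uncapacitated minimum-cost flow problem with $n$ arcs and a bounded dual feasible region such that $s(t)$ and $y(t)$ both have total curvature $\Omega(n^{5/4})$.*

The worst-case exponent for totally unimodular matrices therefore lies between $5/4$ and $2$. We do not determine it.

### 1.2 Techniques

**Critical times and activity.** Fix basic optimal solutions $x^\star,s^\star$, and call the numbers $\log(x_i^\star s_j^\star)$ *critical times*. We define a function $\varphi(t)$, the *activity*. It is a smoothed count of the indices $k$ for which $x_k(t)$ is comparable to an entry of $x^\star$ and $s_k(t)$ is comparable to an entry of $s^\star$. The activity bounds the nonlinearity of the path. It decays exponentially away from the critical times, and its integral is $O(n^2\log(n\bar\chi))$.

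**Short segments.** Differentiating the path bounds its rate of turning by a quantity linear in $\bar\chi$, which can be exponential in the input size. To obtain a logarithm, we continue the velocity to a complex disc of radius about $1/\sqrt{1+\varphi}$. We show that its Euclidean norm grows by a factor of at most $2\bar\chi$ on this disc. The formulas of Jensen and Crofton then bound the curvature near the center by $O(1+\log\bar\chi)$.

**Long segments.** The gaps between critical times can be arbitrarily long. There the velocity $v$ nearly solves $\ddot v=v$. This confines all but $O(1)$ of the curvature in a gap to one short interval.

### 1.3 Related Work

Vavasis and Ye [VY96] showed that the central path consists of $O(n^2)$ short curved parts separated by nearly straight ones. Monteiro and Tsuchiya [MT08] bounded a different quantity, the curvature integral of Sonnevend, Stoer, and Zhao [SSZ91], by $O(n^{3.5}\log(n\bar\chi^*_A))$. Here $\bar\chi^*_A$ is the infimum of $\bar\chi$ over column rescalings. See [ENV22, Section 7.3] for a survey of both notions of curvature.

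These results measure straightness in the local norm of the barrier. They do not directly control the Euclidean tangent, since a curve can stay close to a line segment while turning many times.

The proof of Lemma 3.2 uses the viewpoint of *polarized segments* from [ADLNV22]. The coordinates are split into those that scale with $\mu$ and those that stay constant, and one measures how strongly the constraints couple the two parts. In [ADLNV22] this coupling is measured by the singular values of a lifting operator; we use a block of a projection matrix. Crofton's formula was applied to the central path in [DMS05], where the intersections are counted algebraically. Our lower bound uses a separation of scales, as in [ABGJ18].

### 1.4 Organization of the Paper

Section 2 collects facts on projections and the central path. Section 3 introduces the activity. Sections 4 and 5 treat short and long segments, and Section 6 combines them to prove Theorem 1.1 and Corollary 1.2. Section 7 proves Theorem 1.3.

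## 2 Preliminaries

### 2.1 Notation

Products, quotients, and powers of vectors are taken coordinatewise. We write $\|\cdot\|$ for the Euclidean or operator norm and $\|\cdot\|_F$ for the Frobenius norm. Let $W=\ker A$. For $p,q>0$, let $\rho(p,q)=\min\{p/q,q/p\}$. Then
$$\rho(p,q)\rho(q,r)\le\rho(p,r),\qquad \rho(p,q)\rho(p',q')\le\rho(pp',qq'). \tag{1}$$

Dots denote derivatives with respect to $t$. If a curve $z$ has nonvanishing velocity $v$, its total curvature on $I$ is
$$\operatorname{TC}(z;I)=\int_I\frac{\|v\wedge\dot v\|}{\|v\|^2}\,dt .$$
A constant curve has total curvature zero.

### 2.2 Linear Algebra Preliminaries

Let the columns of $M$ form a basis of $W$ or of $W^\perp$. For each nonsingular maximal row submatrix $M_J$, let $P_Jh=MM_J^{-1}h_J$. For either subspace, $\max_J\|P_J\|=\bar\chi$. For $W^\perp$, this follows by taking $M=A^\top$. The projections for $W$ are the matrices $I-P_J^\top$ obtained from those for $W^\perp$, and $\|I-P\|=\|P\|$ for every projection $P\ne0,I$.

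Let $D$ be a complex diagonal matrix with $M^\top DM$ invertible, and let $P_D=M(M^\top DM)^{-1}M^\top D$. Cramer's rule and the Cauchy–Binet formula give the classical identities (see, e.g., [BT90])
$$\det(M^\top DM)=\sum_J\det(M_J)^2\det(D_J),\qquad P_D=\sum_J\frac{\det(M_J)^2\det(D_J)}{\det(M^\top DM)}\,P_J. \tag{2}$$
They are algebraic in $D$, so they hold over $\mathbb C$. Writing $|D|$ for the entrywise absolute value, we obtain
$$\|P_D\|\le\bar\chi\,\frac{\det(M^\top|D|M)}{|\det(M^\top DM)|}. \tag{3}$$
In particular, $\|P_D\|\le\bar\chi$ when $D$ is positive.

For a real orthogonal projection $\Pi$, define a seminorm on $\mathbb C^n$ by $\sigma(h)=\|(I-\Pi)\operatorname{diag}(h)\Pi\|_F$. Expanding the trace and using $\sum_l\Pi_{kl}^2=\Pi_{kk}$ gives
$$\sigma(h)^2=\frac12\sum_{k,l}\Pi_{kl}^2\,|h_k-h_l|^2. \tag{4}$$
We have $\sigma(\mathbf 1)=0$ and $\sigma(h)\le\|h\|$. Replacing $\Pi$ by $I-\Pi$ leaves $\sigma$ unchanged.

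### 2.3 Preliminaries on the Central Path

From now on, the columns of $M$ form a basis of $W$, and $X=\operatorname{diag}(x(t))$. We let $\Pi=\Pi(t)$ be the orthogonal projection onto $x^{-1}W$, whose orthogonal complement is $s^{-1}W^\perp$. Set
$$u=\dot x/x,\qquad w=u(\mathbf 1-u),\qquad P=X\Pi X^{-1}=P_{X^{-2}} .$$
Differentiating $xs=e^t\mathbf 1$ gives $\dot s/s=\mathbf 1-u$. Hence $u=\Pi\mathbf 1$, and by orthogonality
$$\textstyle\sum_kw_k=0,\qquad \|2u-\mathbf 1\|^2=n. \tag{5}$$
Differentiating $M^\top x^{-1}=M^\top c/\mu$ gives
$$\mu\,M^\top X^{-2}\dot x=M^\top c. \tag{6}$$

Fix basic optimal solutions $x^\star$ and $s^\star$. Their supports are disjoint, and have sizes at most $m$ and $n-m$, respectively. Any two feasible pairs satisfy $\langle x-x',s-s'\rangle=0$. Expanding this identity and dropping nonnegative terms yields the standard bounds (cf. [VY96])
$$x^\star\le n\,x(t),\quad s^\star\le n\,s(t),\qquad x(t)\le2n\,x(t'),\quad s(t)\le 2n\,s(t')\quad\text{for }t\le t'. \tag{7}$$
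Since $s^\star-s\in W^\perp$ and $x^\star-x\in W$, we also have
$$u=\Pi(s^\star/s),\qquad \mathbf 1-u=(I-\Pi)(x^\star/x). \tag{8}$$

The setting is symmetric under exchanging $(x,W,u,\Pi)$ with $(s,W^\perp,\mathbf 1-u,I-\Pi)$. This exchange preserves $\bar\chi$, $w$, and $\sigma(u)$.

If $s^\star=0$ or $x^\star=0$, then (8) shows that one of $x(t),s(t)$ is constant and the other moves along a ray. Theorem 1.1 is then trivial, so we exclude this case. It follows that $\dot x$ never vanishes. Indeed, otherwise (6) gives $c\in W^\perp$, so the positive vector $x(t)$ is optimal and $s^\star=0$. By symmetry, $\dot s$ never vanishes.

## 3 The Activity of the Central Path

In this section, $i$ ranges over the support of $x^\star$ and $j$ over the support of $s^\star$. Let $t_{ij}=\log(x_i^\star s_j^\star)$, and let $\mathcal T$ be the set of these critical times. Then $1\le|\mathcal T|\le m(n-m)$. Write $d(t)$ for the distance from $t$ to $\mathcal T$.

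With $K=4n^5\bar\chi^3$, define
$$\alpha_k=\sum_i\rho(x_k,x_i^\star),\qquad \beta_k=\sum_j\rho(s_k,s_j^\star),\qquad \varphi_k=\min\{1,K\alpha_k\beta_k\}.$$
The *activity* is the continuous function $\varphi(t)=\sum_{k=1}^n\varphi_k(t)\le n$.

**Lemma 3.1.** *For all $k$ and $l$,*
$$|\Pi_{kl}|\le\bar\chi\,\rho(x_k,x_l),\qquad |u_k|\le n^2\bar\chi\,\beta_k,\qquad |1-u_k|\le n^2\bar\chi\,\alpha_k .$$

*Proof.* We have $|x_k\Pi_{kl}/x_l|=|P_{kl}|\le\bar\chi$. The first bound follows because $\Pi$ is symmetric.

By (7), $s_j^\star/s_j\le n$, and therefore $s_j^\star/s_j\le n^2\rho(s_j,s_j^\star)$. Since $\rho(x_k,x_j)=\rho(s_k,s_j)$, equations (8) and (1) give
$$|u_k|\le n^2\bar\chi\sum_j\rho(s_k,s_j)\rho(s_j,s_j^\star)\le n^2\bar\chi\,\beta_k .$$
The third bound is symmetric. ∎

**Lemma 3.2.** *At every time, $\|w\|_1\le2\varphi$ and $\sigma(u)^2\le6\varphi$.*

*Proof.* By Lemma 3.1, $w_k\le\min\{1/4,\,n^4\bar\chi^2\alpha_k\beta_k\}\le\varphi_k$. The entries of $w$ sum to zero, so $\|w\|_1\le2\varphi$.

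Let $N=\{k:u_k\ge1/2\}$, with indicator vector $\mathbf 1_N$. Comparing coordinates shows that $\|u-\mathbf 1_N\|^2\le\|w\|_1\le2\varphi$.

For $k\in N$ and $l\notin N$, we have $4|u_k||1-u_l|\ge1$. Lemma 3.1 and (1) then give
$$|\Pi_{kl}|\le4n^4\bar\chi^3\,\rho(x_k,x_l)\,\alpha_l\beta_k\le4n^4\bar\chi^3\alpha_k\beta_k .$$
Since $\sum_l\Pi_{kl}^2\le1$, it follows that $\sum_{l\notin N}\Pi_{kl}^2\le\varphi_k$. By (4), $\sigma(\mathbf 1_N)^2\le\varphi$. Hence
$$\sigma(u)^2\le2\sigma(\mathbf 1_N)^2+2\|u-\mathbf 1_N\|^2\le6\varphi.\qquad ∎$$

The next lemma shows that the activity is small most of the time.

**Lemma 3.3.** *We have $\varphi(t)\le Kn^3e^{-d(t)}$ for all $t$, and $\int_{\mathbb R}\varphi\,dt=O(n^2\log(n\bar\chi))$.*

*Proof.* By (1) and $x_ks_k=e^t$,
$$\rho(x_k,x_i^\star)\,\rho(s_k,s_j^\star)\le e^{-|t-t_{ij}|}. \tag{9}$$
Summing over $i,j,k$ proves the first claim.

For the second, fix $k$ and let $R=2\log(Kn^2)$. Call a time *active* if there are witnesses $i,j$ for which both factors on the left of (9) are at least $e^{-R}$. At any other time, each product in (9) is at most $e^{-R}$, and hence at most $e^{-R/2-|t-t_{ij}|/2}$. The inactive times therefore contribute at most $4Kn^2e^{-R/2}=4$ to $\int\varphi_k$.

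Let $\ell=4R+2\log(2n)$. Consider active times $t_1<t_2<\cdots$ that are more than $\ell$ apart, and choose witnesses for each. Between $t_p$ and $t_{p+1}$, one of $x_k,s_k$ grows by a factor larger than $e^{\ell/2}=2ne^{2R}$. Suppose it is $x_k$. By (7),
$$x_k(t_{p+1})>e^{2R}x_k(t_{p'})\qquad\text{for all }p'\le p .$$
So the witness $i$ at time $t_{p+1}$ has not been used before. If instead $s_k$ grows, then the witness $j$ is new.

There are at most $n$ possible witnesses, so the sequence has at most $n$ terms. A maximal such sequence shows that the active times are covered by $n$ intervals of length $2\ell$. Thus $\int\varphi_k\le2n\ell+4$. Summing over $k$ completes the proof. ∎

## 4 The Curvature of Short Segments

In Sections 4–6, $z$ denotes any of the curves in Theorem 1.1 and $v=\dot z$. If no linear map is applied, then $\gamma=1$. The goal of this section is the following bound.

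**Proposition 4.1.** *For every compact interval $I$,*
$$\operatorname{TC}(z;I)\le5\big(1+\log(2\gamma\bar\chi)\big)\Big(1+200\int_I\sqrt{1+\varphi}\,dt\Big).$$

### 4.1 Complex Continuation of the Velocity

**Lemma 4.2.** *Fix $t_0$, and let $r=1/\big(50\sqrt{1+\varphi(t_0)}\big)$. As a function of $\theta=e^{t-t_0}-1$, the velocity $v$ extends holomorphically to the disc $|\theta|<r$. On this disc, its norm is at most $2\gamma\bar\chi\|v(t_0)\|$.*

*Proof.* Let $\varepsilon=1/50$. In this proof, $u,w,\Pi,\sigma$ are evaluated at $t_0$, and the subscript $0$ also refers to $t_0$.

*Extending the path.* By Lemma 3.2, every $|u_k|$ and $|1-u_k|$ is at most $1+\sqrt{|w_k|}\le2\sqrt{1+\varphi(t_0)}$. Thus, for $|\theta|<r$,
$$\|\theta u\|_\infty\le 2\varepsilon,\quad \|\theta(\mathbf 1-u)\|_\infty\le2\varepsilon,\quad \|\theta^2w\|\le2\varepsilon^2,\quad \sigma(\theta u)\le\sqrt6\,\varepsilon. \tag{10}$$
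For $\zeta\in\mathbb C^n$, put
$$x=x_0\big(\mathbf 1+\theta u+\Pi\zeta\big),\qquad s=s_0\big(\mathbf 1+\theta(\mathbf 1-u)+(I-\Pi)\zeta\big).$$
These vectors satisfy the linear equations of (LP) over $\mathbb C$. The equation $xs=\mu_0(1+\theta)\mathbf 1$ is equivalent to
$$\zeta=\Psi(\zeta):=-\big(\theta u+\Pi\zeta\big)\big(\theta(\mathbf 1-u)+(I-\Pi)\zeta\big).$$
On the ball $\|\zeta\|\le\varepsilon$, (10) shows that $\|\Psi(\zeta)\|\le7\varepsilon^2\le\varepsilon$ and that $\Psi$ is $6\varepsilon$-Lipschitz. The iterates of $\Psi$ starting from $0$ are polynomials in $\theta$, and they converge uniformly to a holomorphic fixed point $\zeta(\theta)$. For real $\theta$, the resulting $x$ and $s$ are real and positive. Hence they lie on the central path.

*Expressing the velocity.* Let $\xi=x/x_0$, so that $\|\xi-\mathbf 1\|_\infty\le3\varepsilon$. Let $D=\operatorname{diag}(x^{-2})$. Equation (6) remains valid for $\dot x=(1+\theta)\,dx/d\theta$. Comparing it at $\theta$ and at $0$ gives
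$$(1+\theta)M^\top D\dot x=M^\top D(\xi^2\dot x_0).$$
We show below that $M^\top DM$ is invertible. Since $\dot x$ lies in the complex span of the columns of $M$, it then follows that
$$(1+\theta)\,\dot x=P_D(\xi^2\dot x_0). \tag{11}$$

*Bounding the projection.* Choose $M=\operatorname{diag}(x_0)Q$, where $Q$ is real with orthonormal columns and $QQ^\top=\Pi$. Put
$$Z=\operatorname{diag}(\xi^{-2}),\qquad G=Q^\top|Z|^2Q,\qquad E=(I-\Pi)ZQ .$$
Then $M^\top DM=Q^\top ZQ$, and
$$(Q^\top ZQ)^*(Q^\top ZQ)=G-E^*E,\qquad (Q^\top|Z|Q)^2\preceq G .$$
By (10), $\sigma(\xi)\le(\sqrt6+1)\varepsilon$. The function $p\mapsto p^{-2}$ is $2.5$-Lipschitz on the disc $|p-1|\le3\varepsilon$. So (4) gives $\|E\|_F=\sigma(\xi^{-2})\le0.18$. Also $G\succeq(1+3\varepsilon)^{-4}I$.

Consequently, the positive semidefinite matrix $G^{-1/2}E^*EG^{-1/2}$ has trace at most $0.1$. This implies
$$|\det(Q^\top ZQ)|^2=\det(G-E^*E)\ge0.9\det G\ge0.9\det(Q^\top|Z|Q)^2 .$$
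Thus $M^\top DM$ is invertible, and (3) gives $\|P_D\|\le1.06\,\bar\chi$.

By (11), $\|\dot x\|\le2\bar\chi\|\dot x_0\|$. The same bound holds for $\dot s$ by symmetry, and hence for $(\dot x,\dot s)$. Applying a linear map costs a factor of at most $\gamma$. ∎

### 4.2 From Growth to Curvature

**Lemma 4.3.** *Let $f$ be a holomorphic vector-valued function on the disc $|\theta|<r$ that is real and nonzero for real $\theta$. Suppose $\|f(\theta)\|\le B\|f(0)\|$ throughout the disc. Then the curve $f/\|f\|$ has length at most $5(1+\log B)$ on $[-r/2,r/2]$.*

*Proof.* Let $g$ be a real standard Gaussian vector, and let $\nu$ be the number of zeros of $g^\top f$ in $[-r/2,r/2]$. By Crofton's formula on the sphere (see [EK95]), the length equals $\pi\,\mathbb E\nu$. For $r/2<r'<r$, Jensen's formula gives, almost surely,
$$\nu\log(2r'/r)\le\frac1{2\pi}\int_0^{2\pi}\log|g^\top f(r'e^{\mathrm i\omega})|\,d\omega-\log|g^\top f(0)| .$$
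For every complex vector $h$, concavity of the logarithm gives $\mathbb E\log|g^\top h|\le\log\|h\|$. Since $f(0)$ is real,
$$\mathbb E\log|g^\top f(0)|=\log\|f(0)\|+\mathbb E\log|g_1|\ge\log\|f(0)\|-1 .$$
Taking expectations and letting $r'\to r$, we obtain $\mathbb E\nu\le(1+\log B)/\log2$. Finally, $\pi/\log2<5$. ∎

*Proof of Proposition 4.1.* Cut $I$ into at most $1+200\int_I\sqrt{1+\varphi}$ intervals, on each of which the integral of $\sqrt{1+\varphi}$ is at most $1/200$. Let $t_0$ minimize $\varphi$ on one of them. This interval has length at most $1/\big(200\sqrt{1+\varphi(t_0)}\big)$. Hence all its points satisfy $|e^{t-t_0}-1|\le2|t-t_0|\le r/2$, with $r$ as in Lemma 4.2. Now apply Lemma 4.3 with $B=2\gamma\bar\chi$. ∎

## 5 The Curvature of Long Segments

We first show that small activity forces an approximate differential equation. The error is measured in the Euclidean norm, relative to the velocity itself.

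**Lemma 5.1.** *At every time,*
$$\|\dot v\|\le\gamma\bar\chi\sqrt n\,\|v\|,\qquad \|\ddot v-v\|\le22\,\gamma\bar\chi\sqrt{n\varphi}\,\|v\| .$$

*Proof.* As in Lemma 4.2, it suffices to treat $v=\dot x$ and $\gamma=1$. Let $Y=\operatorname{diag}(2u-\mathbf 1)$, so that $\|Y\|\le\sqrt n$ by (5). Differentiating (6) gives $M^\top X^{-2}(\dot v-Yv)=0$. Since $\dot v\in W$,
$$\dot v=PYv. \tag{12}$$
This proves the first bound.

Dividing (12) by $x$ gives $\ddot x/x=\Pi(u-2w)$. Hence $\dot u=\ddot x/x-u^2=w-2\Pi w$. Differentiating the formula for $P_{X^{-2}}$ gives $\dot P=-PY(I-P)$, so that $PYP=PY+\dot P$. We also have $Y^2=I-4\operatorname{diag}(w)$. Differentiating (12) therefore yields
$$\ddot v=2\dot PYv+P(\dot Y+Y^2)v=v+2\dot PYv-P\big((2w+4\Pi w)v\big). \tag{13}$$

To bound $\dot P$, use (2) to write $P=\sum_Jp_JP_J$. Here $p_J$ is the probability distribution proportional to $\det(M_J)^2\prod_{k\in J}x_k^{-2}$. Let $u(J)=\sum_{k\in J}u_k$. Then $\dot p_J=-2p_J\big(u(J)-\mathbb Eu(J)\big)$, and so
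$$\|\dot P\|\le2\bar\chi\sqrt{\operatorname{Var}u(J)} .$$
Let $Q$ have orthonormal columns with $QQ^\top=\Pi$, and let $U=\operatorname{diag}(u)$. By (2), $\mathbb Ee^{\tau u(J)}=\det(Q^\top e^{\tau U}Q)$. The second derivative of the logarithm at $\tau=0$ is
$$\operatorname{Var}u(J)=\operatorname{tr}(\Pi U^2)-\operatorname{tr}(\Pi U\Pi U)=\sigma(u)^2 .$$
Now (13), Lemma 3.2, and $\varphi\le n$ give
$$\|\ddot v-v\|\le\big(4\bar\chi\sqrt{6n\varphi}+12\bar\chi\varphi\big)\|v\|\le22\bar\chi\sqrt{n\varphi}\,\|v\|.\qquad ∎$$

**Lemma 5.2.** *Let $I$ be a compact interval and $B\ge1$. Suppose that on $I$,*
$$\|\dot v\|\le B\|v\|,\qquad \|\ddot v-v\|\le\delta(t)\|v\|,\qquad \delta\le\tfrac12,\qquad \int_I\delta\le1 .$$
*Then there is an interval $I'\subseteq I$ of length at most $4+2\log B$ such that $\operatorname{TC}(z;I\setminus I')\le4$.*

*Proof.* Let $g=\frac d{dt}\log\|v\|$. Since $\|\dot v\|\ge|g|\,\|v\|$,
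$$\dot g=\frac{\|\dot v\|^2+\langle v,\ddot v\rangle}{\|v\|^2}-2g^2\ge1-\delta-g^2 .$$
Thus $\dot g\ge1/4$ whenever $|g|\le1/2$. It follows that $I$ splits into three consecutive, possibly empty, intervals on which $g<-1/2$, $|g|\le1/2$, and $g>1/2$. The middle one has length at most $4$.

Suppose the third interval starts at $t_1$. On it, $\|v(t)\|^2\ge e^{t-\tau}\|v(\tau)\|^2$ for $t\ge\tau$. The derivative of $v\wedge\dot v$ is $v\wedge(\ddot v-v)$, which has norm at most $\delta\|v\|^2$. Hence
$$\frac{\|v\wedge\dot v\|}{\|v\|^2}(t)\le Be^{-(t-t_1)}+\int_{t_1}^t\delta(\tau)e^{-(t-\tau)}\,d\tau .$$
The integral of the right-hand side over the times $t\in I$ with $t\ge t_1+\log B$ is at most $2$. Reversing time gives the corresponding bound on the first interval. Take $I'$ to be the middle interval together with the adjacent portions, each of length at most $\log B$, omitted from these two estimates. ∎

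## 6 Proof of the Upper Bound

*Proof of Theorem 1.1.* Let $L=\log(n\gamma\bar\chi)$. It suffices to bound $\operatorname{TC}(z;I)$ uniformly over compact intervals $I$.

Put $\delta=22\gamma\bar\chi\sqrt{n\varphi}$. By Lemma 3.3, there is $R'=O(L)$ such that
$$\delta(t)\le\tfrac14e^{-(d(t)-R')/2} .$$
Let $S_0=\{t\in I:d(t)\le R'\}$. The set $I\setminus S_0$ has at most $|\mathcal T|+1$ components. On each of them, $\delta\le1/4$ and $\int\delta\le1$. By Lemma 5.1, we may apply Lemma 5.2 to the closure of each component with $B=\gamma\bar\chi\sqrt n$.

Let $S$ be the union of $S_0$ and the resulting exceptional intervals. Then
$$\operatorname{TC}(z;I\setminus S)\le4(|\mathcal T|+1).$$
The set $S$ consists of at most $2|\mathcal T|+1$ intervals, of total length $|S|=O(m(n-m)L)$. By the Cauchy–Schwarz inequality and Lemma 3.3,
$$\int_S\sqrt{1+\varphi}\le\sqrt{|S|\Big(|S|+\int_{\mathbb R}\varphi\Big)}=O\big(n\sqrt{m(n-m)}\,L\big). \tag{14}$$
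Applying Proposition 4.1 to each interval of $S$ gives $\operatorname{TC}(z;S)=O\big(n\sqrt{m(n-m)}\,L^2\big)$. ∎

*Proof of Corollary 1.2.* Let $A$ be integral. By Cramer's rule, the entries of $A_B^{-1}A$ and $A_B^{-1}$ are at most $\Delta$ in absolute value. Hence $\bar\chi\le n\Delta$, and the singular values of $A$ lie in $[1/(n\Delta),n\Delta]$. Since $A^\top\dot y=-\dot s$, the maps $\dot s\mapsto\dot y$ and $(\dot x,\dot s)\mapsto(\dot x,\dot y,\dot s)$ have condition number $O(n^2\Delta^2)$. Theorem 1.1 now applies.

For rational $A$, clear the denominators in each row. This gives $\log(n\Delta)=O(L_A)$. It leaves $x$ and $s$ unchanged, and rescales the coordinates of $y$ by factors between $2^{-O(L_A)}$ and $2^{O(L_A)}$. ∎

## 7 A Lower Bound for Network Matrices

### 7.1 The Construction

Let $q$ be a sufficiently large integer. We use a parameter $T\to\infty$. Asymptotic notation in Sections 7.1 and 7.2 refers to this limit, with $q$ fixed.

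For $1\le r\le q^2$, let $C_r=T^{-2r}$ and $\omega_r=T^{-5qr}$. We introduce a variable $z_r$ for each $r$, and a variable $\eta_{kl}$ for each unordered pair of distinct residues $k,l$ modulo $q$. Write $F_k=\sum_{r\equiv k}z_r$. The program is
$$\min\ \sum_r\omega_rz_r\quad\text{subject to}\quad 0\le z_r\le C_r,\qquad 0\le\eta_{kl},\quad \eta_{kl}\le F_k,\quad \eta_{kl}\le F_l. \tag{15}$$
It has $n=2q^2+3\binom q2$ inequalities, and its feasible region is a full-dimensional polytope.

Introduce the potentials $p_r=z_r+z_{r+q}+z_{r+2q}+\cdots$. In the variables $y=(p,\eta)$, every inequality bounds one variable or a difference of two variables. Thus (15) is the dual of an uncapacitated minimum-cost flow problem with $n$ arcs, and $s$ is its vector of slacks.

As $\mu$ decreases, the variables $z_r$ collapse one at a time. Each collapse takes one sum $F_k$ past all the other sums. Whenever $F_k$ passes $F_l$, the variable $\eta_{kl}$ starts to move, and the tangent turns.

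We now derive the equations of the central path. Stationarity of the barrier in $\eta_{kl}$ reads $1/\eta_{kl}=1/(F_k-\eta_{kl})+1/(F_l-\eta_{kl})$. Therefore
$$\eta_{kl}=\tfrac13\Big(F_k+F_l-\sqrt{F_k^2-F_kF_l+F_l^2}\Big)\le\tfrac12\min\{F_k,F_l\}. \tag{16}$$
The derivative $\partial\eta_{kl}/\partial F_k$ lies in $[0,1/2]$. It tends to $1/2$ as $F_k/F_l\to0$, and to $0$ as $F_k/F_l\to\infty$.

For $j\equiv k$, stationarity in $z_j$ reads
$$\frac{\omega_j}\mu-\frac1{z_j}+\frac1{C_j-z_j}=g_k:=\sum_{l\ne k}\frac1{F_k-\eta_{kl}},\qquad \frac{q-1}{F_k}\le g_k\le\frac{2(q-1)}{F_k}. \tag{17}$$
Let $V=\max_k|\dot F_k|$ and $h_j=z_j^{-2}+(C_j-z_j)^{-2}$. By (16), $|\dot\eta_{kl}|\le V$. Differentiating (17) gives
$$h_j\dot z_j=\frac{\omega_j}\mu+\dot g_k,\qquad |\dot g_k|\le\frac{8qV}{F_k^2}. \tag{18}$$

### 7.2 The Tangent at Selected Times

Fix $1\le r\le q^2-q$ and $0\le i\le q-1$. Consider the point of the central path with
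$$\mu=\mu_{r,i}:=\omega_r\lambda,\qquad \lambda=T^{-2(r+i)-1}.$$
Subscripts of $F$, $g$, and $\eta$ are read modulo $q$.

**Lemma 7.1.** *For sufficiently large $T$, the following hold at $\mu_{r,i}$.*

1. *Both $\|\dot s\|$ and $\|\dot y\|$ lie in $[V/2,\,4\sqrt q\,V]$, and $V>0$.*
2. *For $1\le e\le i$, we have $|\dot\eta_{r,r+e}|\ge(1/2-6/q)V$.*
3. *For $i<e\le q-1$, we have $|\dot\eta_{r,r+e}|\le6V/q$.*

*Proof.* The choice of parameters gives $C_{r+q}=o(\lambda)$ and $\lambda=o(C_r)$, as well as
$$\frac\mu{\omega_j}=o(C_{r+q})\quad(j<r),\qquad \frac{C_j\omega_j}\mu=o(1),\quad \frac{C_j^2\omega_j}\mu=o(\lambda)\quad(j>r). \tag{19}$$

*Positions.* For $j>r$, (17) and (19) imply $z_j\ge(1/2-o(1))C_j$. In particular, every $F_k$ is $\Omega(C_{r+q})$, and so every $g_k$ is $O(1/C_{r+q})$. For $j<r$, (17) now gives $z_j\le(1+o(1))\mu/\omega_j=o(C_{r+q})$.

For $j=r$, (17) and $F_r\ge z_r$ give $z_r\le2q\lambda$. Then $1/(C_r-z_r)=o(1/\lambda)$, and (17) also gives $z_r\ge(1-o(1))\lambda$. We conclude that
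$$z_r=\Theta(\lambda),\qquad F_r=\Theta(\lambda),\qquad F_{r+e}=\Theta(C_{r+e})\quad(1\le e\le q-1). \tag{20}$$

*Velocities.* If $j<r$ or $j\ge r+q$, then $z_j=o(F_j)$. Using $h_j\ge z_j^{-2}$ in (18), together with (19), gives $|\dot z_j|=o(\lambda)+o(V)$.

If $r<j<r+q$, then $1/z_j\ge\omega_j/\mu$ for large $T$. So (17) gives $1/(C_j-z_j)\ge(q-1)/F_j$. By (18) and (19),
$$|\dot z_j|\le\frac{C_j^2\omega_j}\mu+\frac{8qV}{(q-1)^2}\le o(\lambda)+\frac{9V}q .$$

For $j=r$, the first of these estimates shows that $\dot z_r=\dot F_r+o(\lambda)+o(V)$. Equations (18) and (20) give
$$\frac1\lambda=h_r\dot z_r-\dot g_r\le\frac{O(V)+o(\lambda)}{\lambda^2}.$$
Thus $\lambda=O(V)$, so $V>0$ and all the error terms above are $o(V)$. It follows that
$$\sum_{j\equiv k}|\dot z_j|\le\frac{10V}q\quad(k\not\equiv r),\qquad |\dot F_r|=V,\qquad |\dot z_r|=(1+o(1))V .$$

In each of $\dot s$ and $\dot y$, every coordinate is at most $2V$ in absolute value. All but $3q$ coordinates are at most $20V/q$, and some coordinate is at least $V/2$. There are at most $4q^2$ coordinates, so part 1 follows for large $q$.

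By (20), the ratio $F_r/F_{r+e}$ tends to $0$ if $e\le i$, and to $\infty$ if $e>i$. Parts 2 and 3 follow from the chain rule in (16), since $\dot F_{r+e}$ contributes at most $5V/q$. ∎

### 7.3 Proof of the Lower Bound

*Proof of Theorem 1.3.* Choose $T$ so large that Lemma 7.1 holds for all pairs $(r,i)$. The values $\mu_{r,i}$ decrease in the lexicographic order of $(r,i)$.

Fix $i\ge1$, and consider the coordinate $\eta_{r,r+i}$ of the unit tangent of $s$ or of $y$. Its absolute value is at most $12/q$ at $\mu_{r,i-1}$, and at least $(1/2-6/q)/(4\sqrt q)$ at $\mu_{r,i}$. For large $q$, the unit tangent therefore travels a distance of at least $1/(10\sqrt q)$ between these two points.

Summing over $r$ and $i$, the total curvature is at least
$$\frac{(q^2-q)(q-1)}{10\sqrt q}.$$
Since $n\le4q^2$, this is $\Omega(n^{5/4})$. ∎
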